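\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Cn}{{\bf C}^n}
\newcommand{\Pn}{{\bf P}^n}
\newcommand{\LL}{{\cal L}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cD}{\overline\Delta}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\begin{center}
{\bf\large LOGARITHMIC GROWTH AND THE GLOBAL\\[1mm]
SUBSOLUTION PROBLEM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip0.5cm

{\small {\sc Abstract.} Ko\l odziej's bounded subsolution problem is
answered in the negative on every compact K\"ahler manifold of
dimension $n\ge2$, in every K\"ahler class. The Monge-Amp\`ere measure
of a continuous potential, multiplied by a smooth function arbitrarily
close to $1$, may keep its mass and yet have no bounded potential. The
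set of Monge-Amp\`ere measures of bounded potentials is not convex. In
$\Cn$, both phenomena occur for smooth plurisubharmonic functions of
the form $\log^+|z|+O(1)$.}

\section{Introduction}

Let $\LL^+$ be the class of plurisubharmonic functions in $\Cn$ such that
\begin{equation}
u(z)=\log^+|z|+O(1).
\label{eq:reg}
\end{equation}
With $d^c=(\partial-\bar\partial)/2\pi i$, the measure $(dd^cu)^n$ of
such a function has mass $1$. Rashkovskii \cite{Ra} showed how the
growth of $u$ controls this mass when the two-sided condition
(\ref{eq:reg}) is dropped. Here we go in the opposite direction and ask
whether (\ref{eq:reg}) can be recognized from the size of the
Monge-Amp\`ere measure.

Subtracting $\frac12\log(1+|z|^2)$ identifies $\LL^+$ with the bounded
$\omega$-plurisubharmonic ($\omega$-psh) functions on $\Pn$, where
$\omega$ is the Fubini-Study form. The question therefore makes sense
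on any compact connected K\"ahler manifold $(X,\omega)$ of dimension
$n$. Put $\omega_\varphi=\omega+dd^c\varphi$ and consider the equation
\begin{equation}
\omega_\varphi^n=\mu,\qquad \mu(X)=\int_X\omega^n.
\label{eq:MA}
\end{equation}
For which $\mu$ does it have a bounded $\omega$-psh solution?

For the Dirichlet problem in a strictly pseudoconvex domain of $\Cn$,
Ko\l odziej \cite{K1} proved that a bounded subsolution produces a
bounded solution. He asked for the global counterpart
(\cite{DGZ}, Section 2.3, Question 15):

\medskip\noindent
{\it If $\mu$ is locally dominated by Monge-Amp\`ere measures of bounded
plurisubharmonic functions, does (\ref{eq:MA}) have a bounded solution?}

\medskip\noindent
As explained in \cite{DGZ}, the hypothesis amounts to
$\mu\le C\omega_u^n$ with a bounded $\omega$-psh function $u$, and an
approach proposed in \cite{K3} contains a gap. It is also noted there
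that a positive answer would make the set of Monge-Amp\`ere measures of
bounded potentials convex. The answer is positive for $n=1$, where the
equation is linear, for measures with $L^p$ densities, $p>1$
\cite{K2}, and for H\"older continuous $u$ \cite{DD}. To our knowledge,
the general case has remained open.

We show that the answer is negative for every $(X,\omega)$ with
$n\ge2$, even if $u$ is continuous and $C$ is arbitrarily close to $1$.
Namely, there are a continuous $\omega$-psh function $u$ and a function
$f\in C^\infty(X)$ with $\int f\,\omega_u^n=0$ such that, for small real
$s$,
$$
\omega_\varphi^n=(1+sf)\,\omega_u^n
\quad\mbox{\it has a bounded solution if and only if }\ s\le0
$$
(Theorems \ref{theo:main} and \ref{theo:sharp}). So bounded solvability
is not a local property of the measure. Nor can it be characterized by
a capacity or integrability condition that passes from $\mu$ to the
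measures dominated by multiples of $\mu$. Convexity fails as well: there
are bounded $\omega$-psh functions $u_0,u_1$ for which
$\frac12(\omega_{u_0}^n+\omega_{u_1}^n)$ has no bounded potential
(Theorem \ref{theo:convex}). For the class $\LL^+$, all the data can be
taken smooth in $\Cn$ (Theorem \ref{theo:Cn}).

The idea is as follows. We construct a holomorphic disc in $X$ along
which $\omega$ has a potential close to a function $x(\zeta)$ with two
properties: $x$ grows from $0$ to a large number $N$, and
$dx\wedge d^cx$ is much smaller than $dd^cx$. On a thin tube around the
disc we consider $P=\max\{x(\zeta),h(z)\}$, where $z$ is the normal
variable and $h$ is plurisubharmonic. The measure $(dd^cP)^n$ lives on
the hypersurface $\{h=x\}$. The second property of $x$ lets us reproduce
almost all of it by a uniformly small perturbation of $\omega$.
Multiplying this measure by $\lambda^n>1$ replaces $P$ by $\lambda P$,
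while the potential of $\omega$ stays the same. This forces an
oscillation of about $(\lambda-1)N$.

The discs are built in Section 2 by the method of Poletsky \cite{P},
which Rosay \cite{Ro} carried over to arbitrary manifolds. What we add
to it is a uniform control of the potential. Gradient bounds of the
above kind go back to Donnelly and Fefferman \cite{DF}. The
perturbations are constructed in Section 3 from the familiar cusp
potential $-\log(-\log|z|)$. The theorems are proved in Section 4.

\section{Discs with large potentials}

From now on, $n\ge2$. We write $\langle v\rangle=dv\wedge d^cv$,
$\Delta_r=\{\zeta\in{\bf C}:|\zeta|<r\}$ and $\Delta=\Delta_1$. A {\it
disc} is a holomorphic map $g$ of a neighbourhood of $\cD$ into $X$.
Lengths of tangent vectors are normalized by
$g^*\omega=|g'|^2dd^c|\zeta|^2$. A disc is {\it regular} if on $\cD$ it
is an immersion without triple points, and the two branches at each
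double point have different tangents.

Let $B\subset X$ be a {\it closed coordinate ball}, i.e. a set
$\{|w|\le R\}$ in a chart whose range contains a larger concentric ball.
A disc $g$ {\it avoids} $B$ if $g(\cD)\cap B=\emptyset$.

We need a standard consequence of Siu's theorem \cite{S} on Stein
neighbourhoods, applied to the graph of a map (see \cite{F}, Chapter 3).

\medskip\noindent
(E) {\it If $S$ is a Stein manifold and $\pi:S\to X$ is holomorphic,
there is a holomorphic map $E$ from a neighbourhood of the zero section
of $\pi^*TX$ to $X$ such that $E(s,0)=\pi(s)$ and the derivative of
$E(s,\cdot)$ at $0$ is the identity.}

\begin{prop}
\label{prop:step}
There are $a_0,C_0>0$, depending only on $X,\omega,B$ and satisfying
$C_0a_0<1/4$, with the following property. Let $0<a<a_0$ and let $g$ be
a disc avoiding $B$. Then for all large even $m$ there are discs $g_m$
avoiding $B$ such that $g_m\to g$ locally uniformly in $\Delta$ and, on
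$\cD$,
\begin{equation}
\bigl|g_m^*\omega-g^*\omega-a^2dd^c|\zeta|^{2m}\bigr|
\le C_0a^3\,dd^c|\zeta|^{2m}+dd^cb_m.
\label{eq:step}
\end{equation}
Here $b_m$ are smooth subharmonic functions, $b_m\to0$ uniformly, and
$dd^cb_m=O(m)\,dd^c|\zeta|^2$.
\end{prop}

{\it Proof.} Let $\bar X$ be $X$ with the conjugate complex structure.
The diagonal of $X\times\bar X$ is totally real, so it has a Stein
neighbourhood. Applying (E) to the first projection, we get a map
$E(p,p',v)$, $v\in T_pX$. Consider the small discs
\begin{equation}
d(\xi)=E(p,p,\,a\xi e_1+a^2\xi^2e_2),\qquad|\xi|\le2,
\label{eq:small}
\end{equation}
where $||e_1|-1|<a$ and $|e_2|<C_1$. For a fixed $C_1$ they have
diameter $O(a)$, and $|d'|^2=a^2+O(a^3)$, uniformly in $p,e_1,e_2$.

Let $q=|w|^2$, and let $\Sigma=\{R\le|w|\le R'\}$, $R'>R$, be a shell
inside the chart. For $p\in\Sigma$,
$$
q(E(p,p,v))=q(p)+2\,{\rm Re}\,[\partial q(v)+H_p(v)]+L_p(v)+O(|v|^3),
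$$
where $H_p$ is a holomorphic quadratic form and $L_p$ is a positive
definite Hermitian form. If
\begin{equation}
\partial q(e_1)=0,\qquad\partial q(e_2)=-H_p(e_1),
\label{eq:steer}
\end{equation}
then $q(d(\xi))\ge q(p)$ for small $a$. Since $\partial q\ne0$ on
$\Sigma$, we can fix $C_1$ so that the second equation has a solution
$|e_2|<C_1$ depending continuously on $p$ and the unit vector $e_1$.

Choose continuous sections $e_1,e_2$ of $g^*TX$ over $\partial\Delta$,
with $|e_1|=1$ and $|e_2|<C_1$, satisfying (\ref{eq:steer}) wherever
$g(\zeta)\in\Sigma$. This is possible because $\ker\partial q$ has rank
$n-1\ge1$, complex vector bundles over closed subsets of a circle are
trivial, and the unit sphere of $\Cn$ is connected. If $a_0$ is small,
all the discs (\ref{eq:small}) with $p=g(\zeta)$, $|\zeta|=1$, avoid
$B$. This remains true under a small perturbation of $e_1,e_2$. So we
may assume that $e_1,e_2$ are Laurent polynomials in a holomorphic frame
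of $g^*TX$.

On a thin annulus $A=\{r_0\le|\zeta|\le1/r_0\}$ put
$$
E_1(\zeta,v)=E(g(\zeta),g(1/\bar\zeta),v),\qquad
V(\zeta,\xi)=a\xi e_1(\zeta)+a^2\xi^2e_2(\zeta),
$$
and $G(\zeta,\xi)=E_1(\zeta,V(\zeta,\xi))$. These maps are holomorphic.
If $A$ is thin enough, then for $\zeta\in A$ and $|\xi|\le2$,
\begin{equation}
G(\zeta,\xi)\notin B,\qquad
\bigl||\partial_\xi G|^2-a^2\bigr|\le C_0a^3,
\label{eq:G}
\end{equation}
with $C_0$ independent of $g$. We decrease $a_0$ to get $C_0a_0<1/4$.

It remains to glue $G(\zeta,\zeta^m)$ to $g$. Let $E_0(\zeta,v)$ be given
by (E) for $\pi=g$. For $\zeta\in A$ and small $v$ we have
$E_0(\zeta,v)=E_1(\zeta,\Gamma(\zeta,v))$, where $\Gamma$ is holomorphic
and $\Gamma(\zeta,v)=v+O(|v|^2)$. Fix $r_1\in(r_0,1)$. By the Laurent
decomposition, the Banach space of bounded holomorphic $\Cn$-valued
functions on $\{r_0<|\zeta|<r_1\}$ is a direct sum $H^+\oplus H^-$. The
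elements of $H^+$ extend boundedly to $|\zeta|<r_1$, and those of $H^-$
extend boundedly to $|\zeta|>r_0$ and vanish at infinity.The map $(v^+,v^-)\mapsto\Gamma(\cdot,v^+)-v^-$ has invertible
derivative at $0$. Hence for large $m$ the equation
$$
\Gamma(\zeta,v^+(\zeta))-v^-(\zeta)=V(\zeta,\zeta^m)
$$
has a solution $v^\pm\in H^\pm$ of norm $O(r_1^m)$. Define
$$
g_m(\zeta)=\begin{cases}
E_0(\zeta,v^+(\zeta)),&|\zeta|<r_1,\\
E_1(\zeta,V(\zeta,\zeta^m)+v^-(\zeta)),&r_0<|\zeta|<2^{1/m}.
\end{cases}
$$
This is a disc avoiding $B$, and $g_m\to g$ locally uniformly in
$\Delta$.

For $r_1\le|\zeta|\le1$ we have, in local coordinates,
$$
g_m'=\partial_\zeta G+m\zeta^{m-1}\partial_\xi G+O(mr_1^m),
\qquad\partial_\zeta G=g'+O(|\zeta|^m),
$$
the derivatives of $G$ being taken at $(\zeta,\zeta^m)$. Together with
(\ref{eq:G}), this gives (\ref{eq:step}) on $\cD$ with the last term
$(Cm|\zeta|^m+\ve_m)\,dd^c|\zeta|^2$, where $\ve_m\to0$. This term equals
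$dd^cb_m$ for
$b_m=Cm(m/2+1)^{-2}|\zeta|^{m+2}+\ve_m|\zeta|^2$. \hfill$\Box$

\medskip
We now iterate this construction.

\begin{prop}
\label{prop:disc}
Let $N>0$ and $0<\delta<1$. For every sufficiently small $a>0$ and every
$\gamma>0$, there are a regular disc $g$ avoiding $B$, a number $r<1$,
and smooth functions $x,\beta,\chi_1,\chi_2$ on $\cD$ such that
\begin{enumerate}
\item[(a)] $x$ is subharmonic and is an increasing function of $|\zeta|$,
$x(0)=0$, $x(r)=N$, and $\langle x\rangle\le25a^2dd^cx$;
\item[(b)] $|\beta|<\delta$ and $g^*\omega+dd^c\beta>dd^cx$ on $\cD$;
\item[(c)] $g^*\omega=dd^c\rho$ near $\cD_r$, where $|\rho-x|<1$ on
$\cD_r$;
\item[(d)] $\chi_i$ have compact support in $\Delta$, $0\le\chi_i\le1$,
$|dd^c\chi_i|\le\gamma\,g^*\omega$, $\chi_1=1$ near $\cD_r$, and
$\chi_2=1$ near $\supp\chi_1$.
\end{enumerate}
\end{prop}

{\it Proof.} Start with a constant disc and apply Proposition
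\ref{prop:step} $k=\lfloor N/a^2\rfloor+1$ times, with exponents
$m_1,\ldots,m_k$ such that $m_{j+1}\ge2m_j$. Denote the resulting disc by
$g$ and put
$$
x=a^2\sum_{j=1}^k|\zeta|^{2m_j}.
$$
Since $N<x(1)\le N+1$, there is $r<1$ with $x(r)=N$.

To estimate the gradient, write $s=|\zeta|$ and $c_j=m_js^{m_j-1}$. Then
$$
dd^cx=a^2\sum c_j^2\;dd^c|\zeta|^2,\qquad
\langle x\rangle=a^4\Bigl(\sum c_js^{m_j}\Bigr)^2dd^c|\zeta|^2.
$$
If $j_0$ is the last index with $s^{m_j}\ge1/2$, the terms of the second
sum with $j\le j_0$ add up to at most $2m_{j_0}\le4c_{j_0}$. Over the
indices with $s^{m_j}<1/2$ we have $\sum s^{m_j}<1$. Thus
$\sum c_js^{m_j}\le5\max c_j$, which proves {\it (a)}.

Adding the inequalities (\ref{eq:step}) gives
$|g^*\omega-dd^cx|\le dd^c(C_0ax+b)$, where $b=\sum b_{m_j}$ can be made
as small as we wish. Let $\beta$ solve $dd^c\beta=dd^cx-g^*\omega$ with
zero boundary values. By the maximum principle,
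$$
|\beta|\le\osc\,(C_0ax+b)<\delta/2,
$$
provided $C_0a(N+1)<\delta/4$ and the $m_j$ are large. This gives
{\it (c)} with $\rho=x-\beta$, and {\it (b)} with equality of the forms.

To obtain {\it (d)}, apply Proposition \ref{prop:step} another $2l$ times,
keeping $x$ and $r$ fixed. Each time we have
$g_m^*\omega\ge g^*\omega-dd^cb_m$, and we replace $\beta$ by
$\beta+b_m$. With large exponents, this preserves {\it (c)} and the
inequalities $|\beta|<\delta/2$ and $g^*\omega+dd^c\beta\ge dd^cx$.

On the annulus $A_m=\{1/4\le|\zeta|^{2m}\le1/2\}$, relation
(\ref{eq:step}) gives $g_m^*\omega>\frac12a^2dd^c|\zeta|^{2m}$ for large
$m$. Since $A_m$ is compact in $\Delta$, we can keep this inequality in
the later steps. We can also make the annuli disjoint from each other
and from $\cD_r$.

Fix a smooth function $\sigma:{\bf R}\to[0,1]$ equal to $1$ on
$(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$. The form
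$dd^c\sigma(|\zeta|^{2m})$ is supported in $A_m$ and is bounded there by
$Ca^{-2}g^*\omega$, with an absolute constant $C$. Let $\chi_1$ be the
average of the first $l$ functions $\sigma(|\zeta|^{2m})$, and let
$\chi_2$ be the average of the last $l$. For large $l$ we get {\it (d)}
with $\gamma/2$ in place of $\gamma$.

Finally, add $\delta|\zeta|^2/4$ to $\beta$. Now {\it (a)--(d)} hold and
persist under small perturbations of $g$. Consider the discs
$E_0(\zeta,v(\zeta))$, where $E_0$ is given by (E) for $\pi=g$, and $v$
is a small polynomial of degree at most $5$ in a holomorphic frame of
$g^*TX$. Their $1$-jets at any three distinct points vary independently.
A zero of the derivative, a tangential double point and a triple point
impose $n$, $2n-1$ and $2n$ conditions at one, two and three points,
respectively. Since $n\ge2$, Sard's theorem shows that almost all these
discs are regular. \hfill$\Box$

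\section{K\"ahler forms near a disc}

A {\it K\"ahler potential} for a K\"ahler form $\theta$ is a function
$u\in C^\infty(X)$ with $\theta_u=\theta+dd^cu>0$. If no form is
mentioned, we mean $\theta=\omega$.

Let $g$ be a regular disc. Restricting the map in (E) to a holomorphic
complement of ${\bf C}g'$ in $g^*TX$, we get a locally biholomorphic map
$$
J:\cD\times\{z\in{\bf C}^{n-1}:|z|\le r_0\}\to X,\qquad
J(\zeta,0)=g(\zeta).
$$
We take $r_0<1/4$ so small that each point of $X$ has at most two
preimages. Functions and forms in $\zeta$, such as $g^*\theta$, are
regarded as defined on this product.

The next statement turns a monotone family of potentials on the disc
into a single potential on $X$.

\begin{prop}
\label{prop:tube}
Let $\theta$ be a K\"ahler form, $K\subset\Delta$ a compact set, and
$T>0$. Let $\psi(\zeta,t)$ be a smooth function on $\Delta\times{\bf R}$
which is nondecreasing in $t$, independent of $t$ for $t\le-T$, and zero
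if $t\ge T$ or $\zeta\notin K$. Assume that
$$
g^*\theta+dd^c_\zeta\psi>0\quad\mbox{for all }t.
$$
Let $\ve>0$ and let $W$ be a neighbourhood of $g(K)$. Then there are a
smooth plurisubharmonic function $h(z)$, strictly increasing in $|z|$
and depending only on it, and a K\"ahler potential $u$ for $\theta$,
supported in $W$, such that
\begin{enumerate}
\item[(a)] $h(0)<-T$, $\{h\le T\}\subset\{|z|<\min(\ve,r_0)\}$, and the
set $Z=K\times\{h\le T\}$ satisfies $J(Z)\subset W$;
\item[(b)] $2\inf\psi-\ve\le u\le0$ and $u(g(\zeta))\le\psi(\zeta,-T)$;
\item[(c)] $J^*\theta_u\ge(1-\ve)\,g^*\theta+dd^c[\psi(\zeta,h(z))]$ on
$Z$.
\end{enumerate}
One function $h$ can be used for finitely many functions $\psi$.
\end{prop}

{\it Proof.} Fix $0<\ve'<\min(\ve,1)/3$ such that
$(1-3\ve')g^*\theta+dd^c_\zeta\psi>0$ for all $t$. Take a cut-off
function $\chi(\zeta)$ equal to $1$ near $K$. Take another one,
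$\kappa(z)$, supported in $|z|<r_1<r_0$ and equal to $1$ for
$|z|\le r_1/2$. We choose them so that
$J(\supp\chi\times\supp\kappa)\subset W$.

Let $S(t)=-(1+e^t)^{-1}$. Then $|S''|\le S'\le1$, and $S'(t)\ge c_Te^t$
for $t\le T$, with some $c_T>0$. Put
$$
\tau=-\log(|z|^2+\nu),\qquad h=\alpha\log(\Lambda/\tau),\qquad
\tilde u=\psi(\zeta,h)+c\,\chi^2\kappa\,S(h).
$$
The parameters will be chosen in this order: $c\in(0,\ve/2)$ small,
$\alpha\in(0,1/2)$ small, $\Lambda>1$ large, $\nu\in(0,1/16)$ small. The
estimates below are uniform in $\nu$, which is needed only to make
$h(0)<-T$.

We have $\tau\ge1$, $dd^c\tau\le0$ and
$-dd^c\tau+\langle\tau\rangle=e^\tau dd^c|z|^2$. Since
$dd^ch=\alpha(-\tau^{-1}dd^c\tau+\tau^{-2}\langle\tau\rangle)$, it follows
that
\begin{equation}
\langle h\rangle\le\alpha\,dd^ch,\qquad
dd^ch\ge\alpha\tau^{-2}e^\tau dd^c|z|^2.
\label{eq:h}
\end{equation}
On $\{h\le T\}$ we have $\tau\ge\Lambda e^{-T/\alpha}$, so this set shrinks
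to the origin as $\Lambda\to\infty$. This gives {\it (a)}, and shows that
$\tilde u$ has compact support. Define
$$
u(p)=\sum_{J(y)=p}\tilde u(y).
$$
This function is smooth, is supported in $W$, and satisfies {\it (b)}.

We first estimate $dd^c\tilde u$ outside $Z$, where $\psi(\zeta,h)=0$. By
the Cauchy-Schwarz inequality and (\ref{eq:h}),
$$
dd^c[\chi^2S(h)]\ge S\,dd^c\chi^2-4S'\langle\chi\rangle
+\chi^2S'\,(dd^ch-2\langle h\rangle)\ge-C_\chi\,dd^c|\zeta|^2.
$$
On $\{|z|\ge r_1/2\}$, the function $S(h)$ tends to $0$ in $C^2$ as
$\Lambda\to\infty$. So for small $c$ and large $\Lambda$,
\begin{equation}
dd^c\tilde u\ge-\ve'J^*\theta\quad\mbox{outside }Z.
\label{eq:out}
\end{equation}

Near $Z$ we have $\chi=\kappa=1$ and
$dd^c[cS(h)]\ge\frac c2S'(h)\,dd^ch$. Since $e^h\ge1/\tau$, relation
(\ref{eq:h}) gives
$$
\tfrac c4S'(h)\,dd^ch\ge\tfrac c4c_T\alpha\tau^{-3}e^\tau dd^c|z|^2
\ge A\,dd^c|z|^2\quad\mbox{on }Z,
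$$
where $A\to\infty$ as $\Lambda\to\infty$. Next,
$$
dd^c[\psi(\zeta,h)]=dd^c_\zeta\psi+\psi_t\,dd^ch+
\bigl(\psi_{tt}\langle h\rangle+d_\zeta\psi_t\wedge d^ch
+dh\wedge d^c_\zeta\psi_t\bigr).
$$
The bracket vanishes unless $|h|\le T$. It is at least
$-\ve'g^*\theta-C\langle h\rangle$, with $C$ independent of
$\alpha,\Lambda,\nu$. For small $\alpha$ it is therefore at least
$-\ve'g^*\theta-\frac c4S'(h)\,dd^ch$. As $\psi_t\ge0$, we obtain two
estimates on $Z$:
\begin{align}
dd^c\tilde u&\ge dd^c[\psi(\zeta,h)]+A\,dd^c|z|^2,\label{eq:in1}\\
dd^c\tilde u&\ge dd^c_\zeta\psi-\ve'g^*\theta+A\,dd^c|z|^2.\label{eq:in2}
\end{align}

Let $y\in Z$, and suppose that $J(y)$ has a second preimage
$y'=(\zeta',z')$. If $y'\notin Z$, its contribution to $dd^cu$ is at
least $-\ve'\theta$ by (\ref{eq:out}). If $y'\in Z$, its contribution is
at least $-C_1\theta+A\,dd^c|z'|^2$ by (\ref{eq:in2}). In this case $y$
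and $y'$ are close to the two preimages of a double point of $g$. The
tangents there are different, so
$$
C_1\theta\le C_2\,(dd^c|z|^2+dd^c|z'|^2).
$$
The constants $C_j$ do not depend on $\Lambda$. Once $A\ge C_2$, the
contribution of $y'$ is thus at least $-\ve'\theta-C_2\,dd^c|z|^2$ in both
cases.

Near $\{z=0\}$ we also have
$J^*\theta\ge(1-\ve')g^*\theta-C_3\,dd^c|z|^2$. Hence
$$
J^*\theta_u\ge(1-2\ve')\,g^*\theta-(C_2+C_3)\,dd^c|z|^2+dd^c\tilde u
\quad\mbox{on }Z.
$$
For $A>C_2+C_3$, estimate (\ref{eq:in1}) gives {\it (c)}, and
(\ref{eq:in2}) gives $\theta_u>0$ on $J(Z)$. Outside $J(Z)$ we have
$\theta_u\ge(1-2\ve')\theta$ by (\ref{eq:out}). All the requirements on
the parameters can be met for finitely many $\psi$ at once.
\hfill$\Box$

\medskip
Let $\Vol$ refer to a fixed smooth volume form on $X$. We say that a
measure $\mu$ {\it forces oscillation $N$ outside $B$} if there is
$\eta>0$ with the following property. Whenever $Y$ is a Borel set with
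$\Vol Y<\eta$ and $\varphi$ is a bounded $\omega$-psh function with
$$
\omega_\varphi^n\ge\mu\quad\mbox{on }X\setminus(B\cup Y),
$$
one has $\osc_X\varphi\ge N$. We call $\eta$ a {\it tolerance}. If
$\omega$ is replaced by $\omega_U$, the number $N$ changes by at most
$\osc U$.

\begin{prop}
\label{prop:key}
Let $0<\ve<1/8$ and $N>0$.
\begin{enumerate}
\item[(a)] There is a K\"ahler potential $u$ with $-\ve\le u\le0$ such
that $(1+\ve)\,\omega_u^n$ forces oscillation $N$ outside $B$.
\item[(b)] Let $U_0,U_1$ be K\"ahler potentials with $-D\le U_i\le0$. Then
there are K\"ahler potentials $U_i'$ with $-D-\ve\le U_i'\le U_i$ such
that $\frac12(\omega_{U_0'}^n+\omega_{U_1'}^n)$ forces oscillation $N$
outside $B$.
\end{enumerate}
The functions $u$ and $U_i'-U_i$ are supported in a compact set of volume
less than $\ve$ which does not meet $B$.
\end{prop}

{\it Proof.} Choose $0<\delta<\ve/20$ so small that
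$\lambda:=(1+\ve)^{1/n}(1-\delta)>1$, and put $N_1=(N+3)/(\lambda-1)$.

Let $\ell$ be a smooth convex function with $\ell(s)=0$ for $s\le-\delta$
and $\ell(s)=s$ for $s\ge\delta$. Then $M(s_1,s_2)=s_2+\ell(s_1-s_2)$ is
a regularized maximum. It is convex and nondecreasing in each variable.
It dominates the maximum and equals it when $|s_1-s_2|\ge\delta$.

Let $F$ be a smooth function with $0\le F'\le1-\delta$, equal to
$(1-\delta)\ell$ on $(-\infty,2\delta]$ and constant on
$[3\delta,\infty)$. Then $0\le F\le3\delta$. Take also a smooth
$1$-periodic function $p$ with $|p|\le1$, $p'>-1$, and $p'=1/2$ near
$[0,1/2]$. The letter $\Phi$ will stand for any of the three increasing
functions
$$
{\rm id}(s)=s,\qquad\Phi_0(s)=s+\delta\,p(s/\delta),\qquad
\Phi_1(s)=s+\delta\,p(s/\delta+1/2).
$$
Near each real number, at least one of $\Phi_0,\Phi_1$ is affine with
slope $3/2$.

\smallskip
{\it The family of potentials on the disc.} Apply Proposition
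\ref{prop:disc} with $N_1$, $\delta$ and $\gamma<1$, and put
$$
Q(\zeta,t)=x+F(t-x).
$$
As a function of $x$, the expression $\Phi(Q)$ has first derivative at
least $\delta\min\Phi'>0$. Its second derivative is bounded independently
of $t$ and $a$. By Proposition \ref{prop:disc}{\it (a)}, we may choose $a$
so small that $\Phi(Q)$ is subharmonic in $\zeta$ for all $t$. The
function
$$
\psi_0=\Phi(Q)-x+\beta-6\delta
$$
then satisfies $g^*\omega+dd^c_\zeta\psi_0>0$ and
$-8\delta<\psi_0<-\delta$. It is nondecreasing in $t$ and independent of
$t$ for $t\le-1$.

Let $T=N_1+2$, and let $\kappa_0(t)$ be a smooth nonincreasing function
equal to $1$ for $t\le T-1$ and to $0$ for $t\ge T$. Put
$$
\psi=\kappa_0(t)\,M(\psi_0,-9\delta\chi_1).
$$
The second factor lies in $[-8\delta,0]$. It vanishes where $\chi_1=0$
and equals $\psi_0$ near $\cD_r$. Since also
$g^*\omega-9\delta\,dd^c\chi_1>0$, the function $\psi$ satisfies the
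hypotheses of Proposition \ref{prop:tube} with $\theta=\omega$ and
$K=\supp\chi_1$.

The set $g(\cD)$ has volume zero. Take a neighbourhood $W$ of it such
that $\overline W$ has volume less than $\ve$ and does not meet $B$.
Proposition \ref{prop:tube} gives one function $h$ and three K\"ahler
potentials $u,u_0,u_1$ supported in $W$, corresponding to
$\Phi={\rm id},\Phi_0,\Phi_1$. The domain
$$
\Pi=\Delta_r\times\{h<N_1\}
$$
is the product of a disc and a ball, and $J(\Pi)\subset W$.

Let $\tilde\rho$ be a potential of $J^*\omega$ near
$\cD_r\times\{0\}$. After adding a harmonic function of $\zeta$, we may
assume that $\tilde\rho(\zeta,0)=\rho(\zeta)$. We take the small
parameter in Proposition \ref{prop:tube} so small that $u,u_0,u_1$ have
values in $[-17\delta,0]$ and, on $\overline\Pi$,
\begin{equation}
|\tilde\rho-x|<1,\qquad J^*\omega_u\ge dd^c[Q(\zeta,h)],\qquad
J^*\omega_{u_i}\ge dd^c[\Phi_i(Q(\zeta,h))].
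\label{eq:forms}
\end{equation}
Here we have used the strict inequalities in Proposition
\ref{prop:disc}{\it (b),(c)}.

\smallskip
{\it The model function.} Put $P=M(h,x)$. This function is smooth and
plurisubharmonic. Where $|h-x|>\delta$, it depends only on $\zeta$ or
only on $z$, so $(dd^cP)^n=0$ there. Near the set $|h-x|\le\delta$ we have
$Q(\zeta,h)=\delta x+(1-\delta)P$. By (\ref{eq:forms}), at each point of
this set in $\Pi$,
$$
J^*\omega_u\ge(1-\delta)\,dd^cP,\qquad
J^*\omega_{u_i}\ge\tfrac32(1-\delta)\,dd^cP\quad\mbox{for at least one }i.
$$
Since $\frac12(\frac32)^n\ge\frac98>1+\ve$, both measures
$\mu=(1+\ve)\omega_u^n$ and $\mu=\frac12(\omega_{u_0}^n+\omega_{u_1}^n)$
satisfy
\begin{equation}
J^*\mu\ge(dd^c(\lambda P))^n\quad\mbox{on }\Pi.
\label{eq:model}
\end{equation}

\smallskip
{\it The oscillation.} We claim that any smooth measure $\mu$ satisfying
(\ref{eq:model}) forces oscillation $N$ outside $B$. Let $\varphi$ and
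$Y$ be as in the definition.

By \cite{CP}, the equation $(dd^cv)^n=f\,dV$, $0\le f\in L^2$, has in a
ball a continuous plurisubharmonic solution with zero boundary values
and $|v|\le C\|f\|_{L^2}^{1/n}$. So if $\eta$ is small, there is a
plurisubharmonic function $v$ near $\overline\Pi$ such that $-1\le v\le0$
and $(dd^cv)^n\ge(dd^c(\lambda P))^n$ on $\Pi\cap J^{-1}(Y)$. The bounded
plurisubharmonic function
$$
w=\varphi\circ J+\tilde\rho+v
$$
then satisfies $(dd^cw)^n\ge(dd^c(\lambda P))^n$ on all of $\Pi$. By the
comparison principle \cite{BT},
$$
(w-\lambda P)(0,0)\le\max_{\partial\Pi}\,(w-\lambda P).
$$
At the origin, $P=0$ and $w\ge\inf\varphi-2$. On $\partial\Pi$, we have
$P\ge N_1$ and $w\le\sup\varphi+N_1+1$. Hence
$$
\osc\varphi\ge(\lambda-1)N_1-3=N.
$$
This proves the claim, and with it {\it (a)}.

\smallskip
{\it Proof of (b).} Before adding $u_i$ to $U_i$, we make $U_i$ constant
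near $g(K)$. Choose $\gamma$ above so small that
$$
g^*\omega_{U_i}-(D+1)\,dd^c\chi_2>0,\qquad i=0,1.
$$
Apply Proposition \ref{prop:tube} to the form $\theta=\omega_{U_i}$ and
the function $-(D+1)\chi_2(\zeta)\kappa_0(t)$. We get functions
$v_i\le0$, supported in $W$, such that $U_i+v_i$ is a K\"ahler potential
and $U_i+v_i\le-D-1$ on $g(K)$. Put
$$
V_i=M(U_i+v_i,\,-D-\delta).
$$
These are K\"ahler potentials with $-D-\delta\le V_i\le U_i$, and
$V_i=U_i$ outside $\supp v_i$. Both are equal to $-D-\delta$ on a
neighbourhood $W'\subset W$ of $g(K)$.

Now construct $h,u_0,u_1$ as above with $W'$ in place of $W$, and put
$U_i'=V_i+u_i$. These are K\"ahler potentials with
$-D-18\delta\le U_i'\le U_i$. Moreover, $\omega_{U_i'}=\omega_{u_i}$ on
$W'\supset J(\Pi)$. So the measure
$\frac12(\omega_{U_0'}^n+\omega_{U_1'}^n)$ satisfies (\ref{eq:model}),
and the claim applies. \hfill$\Box$

\section{Monge-Amp\`ere measures}

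Let $\Omega\subset X$ be an open set biholomorphic to a ball or to $\Cn$.
We exhaust it by concentric closed coordinate balls
$B_1\subset B_2\subset\ldots$

\begin{theo}
\label{theo:main}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\ge2$, and
let $0<\ve<1$. There is a continuous $\omega$-psh function $u$ such that
\begin{enumerate}
\item[(a)] $|u|\le\ve$, the measure $\omega_u^n$ is absolutely continuous,
and $\omega_u$ is a smooth K\"ahler form on $\Omega$;
\item[(b)] if $\lambda>1$, no bounded $\omega$-psh function $\varphi$
satisfies $\omega_\varphi^n\ge\lambda\,\omega_u^n$ outside a compact
subset of $\Omega$.
\end{enumerate}
\end{theo}

{\it Proof.} We construct K\"ahler potentials $U_j$ and numbers
$\ve_j\le2^{-j-3}\ve$, starting from $U_0=0$. Given $U_{j-1}$, apply
Proposition \ref{prop:key}{\it (a)} to the form $\omega_{U_{j-1}}$, the
ball $B_j$, and the numbers $\ve_j$ and $j+1$. Let $u_j$ be the resulting
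function, and put $U_j=U_{j-1}+u_j$. Since $\osc U_{j-1}\le1$, the measure
$(1+\ve_j)\omega_{U_j}^n$ forces oscillation $j$ outside $B_j$ with
respect to $\omega$. Let $\eta_j$ be a tolerance for it. At each step we
take $\ve_j$ so small that $K_j=\supp u_j$ satisfies
\begin{equation}
\Vol K_j<2^{-j}\eta_i\quad\mbox{for all }i<j,\qquad
\int_{K_j}\omega_{U_{j-1}}^n<2^{-j}.
\label{eq:K}
\end{equation}

The functions $U_j$ converge uniformly to an $\omega$-psh function $u$
with $|u|\le\ve$, and $u=U_{j-1}$ on $B_j$. The measures $\omega_{U_j}^n$
and $\omega_{U_{j-1}}^n$ have equal masses and agree outside $K_j$. By
(\ref{eq:K}), their difference has total variation at most $2^{1-j}$.
Hence the weak convergence $\omega_{U_j}^n\to\omega_u^n$ holds in total
variation. This proves {\it (a)}. It also shows that
$$
\omega_u^n=\omega_{U_j}^n\quad\mbox{outside }Y_j=\bigcup_{i>j}K_i,
\qquad\Vol Y_j<\eta_j.
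$$

Suppose that a bounded function $\varphi$ violates {\it (b)}. For all
large $j$ we then have $\omega_\varphi^n\ge(1+\ve_j)\omega_{U_j}^n$
outside $B_j\cup Y_j$. Thus $\osc\varphi\ge j$ for all large $j$, a
contradiction. \hfill$\Box$

\medskip
For this function $u$, the value $\lambda=1$ is an exact threshold.

\begin{theo}
\label{theo:sharp}
Let $u$ be as in Theorem \ref{theo:main}, and let $f\ge0$ be a bounded
Borel function with $\int_Xf\,\omega_u^n=\int_X\omega^n$. The equation
$$
\omega_\varphi^n=f\,\omega_u^n
$$
\begin{enumerate}
\item[(a)] has no bounded $\omega$-psh solution if $f\ge\lambda>1$ outside
a compact subset of $\Omega$;
\item[(b)] has a bounded $\omega$-psh solution if $f\le\lambda<1$ outside a
compact subset of $\Omega$.
\end{enumerate}
In particular, let $0\le\chi\in C_0^\infty(\Omega)$ satisfy
$\int\chi\,\omega_u^n=\int\omega^n$, and let $f=1+s(1-\chi)$ with small
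$|s|$. Then a bounded solution exists if and only if $s\le0$.
\end{theo}

{\it Proof.} Part {\it (a)} is contained in Theorem \ref{theo:main}.

Part {\it (b)} follows by a standard comparison argument. Since $u$ is
smooth on $\Omega$, we have
$f\omega_u^n\le\lambda\omega_u^n+C\omega^n$. By \cite{GZ}, a measure of
the right mass that does not charge pluripolar sets has a potential
$\varphi$ in the class ${\cal E}(X,\omega)$ of functions with full mass,
and the comparison principle holds in this class.

Choose $c,t\in(0,1)$ with $\lambda\le ct^n$, and put
$C'=Cc^{-1}(1-t)^{-n}$. Take $k$ so large that $A=\{\varphi<-k\}$
satisfies $C'\int_A\omega^n<\int_X\omega^n$. By \cite{K2}, there are a
constant $c'>0$ and a bounded $\omega$-psh function $v$ with
$\omega_v^n=(C'{\bf 1}_A+c')\,\omega^n$. Let
$w=tu+(1-t)v-{\rm const}$, with the constant chosen so that $w\le-k$.
Then
$$
\omega_w^n\ge t^n\omega_u^n+(1-t)^n\omega_v^n,
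$$
so $\omega_\varphi^n\le c\,\omega_w^n$ on $A\supset\{\varphi<w\}$. The
comparison principle gives
$$
\int_{\{\varphi<w\}}\omega_w^n\le\int_{\{\varphi<w\}}\omega_\varphi^n
\le c\int_{\{\varphi<w\}}\omega_w^n,
$$
so these integrals vanish. As $\omega_w^n$ dominates a volume form,
$\varphi\ge w$ almost everywhere, and hence everywhere.

The last assertion follows from {\it (a)} and {\it (b)}, together with the
solution $\varphi=u$ for $s=0$. \hfill$\Box$

\medskip
{\it Remark.} In a chart where $\omega=dd^c\rho$, the measure
$f\omega_u^n$ is dominated by the Monge-Amp\`ere measure of the
continuous plurisubharmonic function $(\sup f)^{1/n}(\rho+u)$. So part
{\it (a)} answers Ko\l odziej's question. By \cite{DD}, the function $u$
cannot be made H\"older continuous.

\begin{theo}
\label{theo:convex}
On every compact K\"ahler manifold $(X,\omega)$ of dimension $n\ge2$,
there are bounded $\omega$-psh functions $u_0,u_1$, smooth on $\Omega$,
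such that the equation
$$
\omega_\varphi^n=\tfrac12\,(\omega_{u_0}^n+\omega_{u_1}^n)
$$
has no bounded $\omega$-psh solution.
\end{theo}

{\it Proof.} Start from $U_{0,0}=U_{1,0}=0$ and apply Proposition
\ref{prop:key}{\it (b)} repeatedly, with the fixed form $\omega$, the
balls $B_j$, and the numbers $\ve_j\le2^{-j-3}$ and $j$. We get two
decreasing sequences of K\"ahler potentials
$U_{i,j}\ge-\ve_1-\ldots-\ve_j$, $i=0,1$. The measure
$$
\mu_j=\tfrac12\,(\omega_{U_{0,j}}^n+\omega_{U_{1,j}}^n)
$$
forces oscillation $j$ outside $B_j$, with some tolerance $\eta_j$. We
choose $\ve_j$ so that the set $K_j$ supporting the $j$-th modification
satisfies (\ref{eq:K}) for both sequences.

The limits $u_0,u_1$ are bounded $\omega$-psh functions, smooth on
$\Omega$. By the monotone convergence theorem of \cite{BT}, the measures
$\mu_j$ converge weakly to $\mu=\frac12(\omega_{u_0}^n+\omega_{u_1}^n)$.
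As in the proof of Theorem \ref{theo:main}, they converge in total
variation, and $\mu=\mu_j$ outside a set of volume less than $\eta_j$. A
bounded solution would therefore have oscillation at least $j$ for every
$j$. \hfill$\Box$

\medskip
Finally, we return to functions of logarithmic growth.

\begin{theo}
\label{theo:Cn}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] There is a smooth strictly plurisubharmonic function
$U\in\LL^+$ with the following property. Let $f>0$ be a smooth function
on $\Cn$, equal to a constant $\lambda$ near infinity, with
$\int_{\Cn}f\,(dd^cU)^n=1$. Then the equation
$$
(dd^cv)^n=f\,(dd^cU)^n
$$
has a solution $v\in\LL^+$ if $\lambda<1$, and has none if $\lambda>1$.
\item[(b)] There are smooth functions $U_0,U_1\in\LL^+$ such that
$\frac12[(dd^cU_0)^n+(dd^cU_1)^n]$ is not the Monge-Amp\`ere measure of
any function in $\LL^+$.
\end{enumerate}
\end{theo}

{\it Proof.} Take $X=\Pn$ with the Fubini-Study form and $\Omega=\Cn$.
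The map $\varphi\mapsto\varphi+\frac12\log(1+|z|^2)$ is a bijection from
the bounded $\omega$-psh functions onto $\LL^+$. Their Monge-Amp\`ere
measures do not charge the hyperplane at infinity. So the assertions
follow from Theorems \ref{theo:sharp} and \ref{theo:convex}.
\hfill$\Box$

\medskip
{\it Remark.} For $\lambda>1$, the equation in {\it (a)} still has a
solution $v\le\log^+|z|+C$ coming from ${\cal E}(\Pn,\omega)$. Functions
in this class have zero Lelong numbers on $\Pn$ \cite{GZ}, and hence zero
directional numbers. Thus $v$ and $U$ have the same total mass and, in
the sense of \cite{Ra}, the same indicator $\max_k\log^+|y_k|$. Their
Monge-Amp\`ere densities are smooth, with ratio as close to $1$ as we
wish, and yet $v-U$ is unbounded.

\end{document}
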